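\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{conj}{Conjecture}

\newcommand{\Abb}{{\mathbb{A}}}
\newcommand{\Cbb}{{\mathbb{C}}}
\newcommand{\Pbb}{{\mathbb{P}}}
\newcommand{\Qbb}{{\mathbb{Q}}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\id}{{\mathrm{id}}}
\DeclareMathOperator{\Proj}{Proj}

\title{The graph of a flop}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\ge 4$ we construct a flop between simply connected
Calabi-Yau manifolds whose graph annihilates a nonzero effective class in
rational cohomology. This disproves the conjecture of C.-L.~Wang that
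pulling back to a common blow-up and pushing forward identifies the rational
cohomology of $K$-equivalent varieties. The analogous statement for rational
$K$-groups is also false.

We determine exactly the bidegrees in which the conjecture holds, and we show
that it fails within every birational class of dimension at least~$4$. All the
examples are derived from three coplanar lines in $\Pbb^3$, blown up in two
opposite orders.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

\subsection{}\label{lead}
The effect of one blow-up on the intersection theory of a variety is well
understood. The Chow group is described in \cite{Ful}, \S6.7, and the Chern
classes are given by a formula of Porteous, which Aluffi extended to arbitrary
regularly embedded centers (\cite{Alu10}). Less is known about two varieties
that have a blow-up in common. Let $f:Y\dashrightarrow X$ be a birational map
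of nonsingular complex projective varieties, and resolve it by birational
morphisms from a nonsingular projective variety~$Z$:
\[
\xymatrix@R=16pt@C=16pt{
& Z \ar[dl]_p \ar[dr]^q \\
Y \ar@{-->}[rr]^f && X
}
\]
The map $f$ is a {\em $K$-equivalence\/} if $p^*K_Y$ and $q^*K_X$ are linearly
equivalent. Flops are $K$-equivalences, and so are all birational maps of
Calabi-Yau manifolds. $K$-equivalent varieties have the same Betti and Hodge
numbers, by work of Batyrev, Kontsevich, Denef and Loeser, and Wang
(\cite{Bat}, \cite{Wan98}; see \cite{Wan02}, \S3). Their total Chern classes
are push-forwards of a single rational class on~$Z$ (\cite{Alu04}).

These theorems are proved by integration, and they do not supply a map between
the two cohomology groups. There is an evident candidate:
\[
f_*:=q_*\,p^*\quad.
\]
This operator is defined on cohomology and on Chow groups. It does not depend
on~$Z$, as it is the correspondence given by the closure
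$\Gamma\subseteq Y\times X$ of the graph of~$f$. The following is the first of
the `Main Conjectures' on $K$-equivalence in \cite{Wan02}, \S4.

\begin{conj}[Wang]
If $f$ is a $K$-equivalence, then $f_*:H^*(Y,\Qbb)\to H^*(X,\Qbb)$ is an
isomorphism.
\end{conj}

This is true for threefolds (\cite{Kol}), and for ordinary flops in every
dimension (\cite{LLW}). Fu suggested that the graph should likewise induce an
isomorphism of $K$-groups with rational coefficients (\cite{Fu}, \S6).
Denominators are certainly needed: the graph of the Mukai flop of a $\Pbb^r$
sends the class of this $\Pbb^r$ to $\pm r$ times the class of its dual.

\subsection{}
We prove that the conjecture is false in every dimension greater than~$3$,
and that it already fails for flops of Calabi-Yau manifolds.

We call $f$ a {\em flop\/} if it is induced by small birational morphisms
$Y\to W\leftarrow X$ onto a normal projective variety, $K_Y$ and $K_X$ are
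pulled back from~$W$, and some divisor on $Y$ is ample over $W$ while its
proper transform on $X$ is anti-ample over~$W$ (cf.~\cite{KM},
Definition~6.10). A {\em Calabi-Yau $n$-fold\/} is a simply connected
nonsingular projective variety of dimension~$n$, with trivial canonical bundle
and with $H^i(\cO)=0$ for $0<i<n$.

\subsection{}\label{exam}
The basic example is a rational fourfold. Take three distinct lines
$\ell_1,\ell_2,\ell_3$ in $\Pbb^3$, contained in a plane and passing through a
point~$o$. Let $M$ be obtained by blowing up $\ell_1$, then the proper
transform of $\ell_2$, and then that of~$\ell_3$. The fiber of $M$ over $o$ is
a chain of rational curves $F_1,F_2,F_3$, numbered in order of appearance.
Blowing up in the opposite order gives a threefold $M'$, with a chain
$F'_1,F'_2,F'_3$.

The group $\Cbb^*$ acts on $M$ and $M'$, by dilations of an affine space
centered at~$o$. For any $\Cbb^*$-variety $Q$, let $Q^\flat\to\Pbb^1$ be the
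bundle with fiber $Q$ associated with $\cO_{\Pbb^1}(-1)$. Set
\[
Y=M^\flat\quad,\quad S=F_1^\flat\quad,\quad T=F_2^\flat\quad,
\]
and define $Y'$, $S'$, $T'$ in the same way from~$M'$. The curve $F_1'$ is
pointwise fixed, so $S'=\Pbb^1\times F_1'$. We will see that the curves
$\Pbb^1\times\{\text{point}\}$ in $S'$ can be flopped. Let $X$ be the result,
and let $f$ be the composition
\[
\xymatrix@1{
f\ :\ Y \ar@{-->}[r]^-g & Y' \ar@{-->}[r] & X\quad.
}
\]

\begin{prop}\label{four}
The varieties $Y$ and $X$ are nonsingular projective fourfolds with globally
generated anticanonical bundles, and $f$ is a flop. Further,
\[
f_*[T]=0
\]
in the Chow group of $X$. The kernel of $f_*$ on $H^*(Y,\Qbb)$ is the line
spanned by~$[T]$.
\end{prop}

\subsection{}
Our main result spreads this example to all higher dimensions, and identifies
the part of the conjecture that survives.

\begin{theorem}\label{main}\mbox{}
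\begin{itemize}
\item[(a)] For every $n\ge 4$ there is a flop $f$ between Calabi-Yau $n$-folds
such that $f_*$ annihilates the class of a nonzero effective cycle of
codimension~$2$. In particular, $f_*$ is injective neither on rational
cohomology nor on rational Chow groups.
\item[(b)] Every variety of dimension $n\ge 4$ has two nonsingular projective
models related by a $K$-equivalence that annihilates such a class.
\item[(c)] Let $0\le i,j\le n$. The map $f_*:H^{i,j}(Y)\to H^{i,j}(X)$ is an
isomorphism for all $K$-equivalences of dimension~$n$ if and only if
\[
\min\,(i,\ j,\ n-i,\ n-j)\le 1\quad.
\]
\end{itemize}
\end{theorem}

\subsection{}
One could try to repair $f_*$ by inserting a class on the blow-up, as in
Riemann-Roch: that is, by using $\alpha\mapsto q_*(\gamma\cdot p^*\alpha)$,
where $\gamma$ is some expression in Chern classes, Segre classes, and
exceptional divisors. No choice of $\gamma$ works.

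\begin{corol}\label{nofix}
Let $f$ be as in Proposition~\ref{four}, or as in Theorem~\ref{main}~(a)
or~(b). Then no class in $A_*(\Gamma)_\Qbb$, homogeneous or not, induces an
isomorphism $H^*(Y,\Qbb)\to H^*(X,\Qbb)$. Hence no complex supported on
$\Gamma$ is the kernel of an equivalence of derived categories. For the
fourfolds of Proposition~\ref{four}, no such complex induces an isomorphism
$K_0(Y)_\Qbb\to K_0(X)_\Qbb$.
\end{corol}

\subsection{}\label{why}
The reason behind Proposition~\ref{four} is short. Reversing the order of the
blow-ups sends $[F_2]$ to $-[F_1']$, so $g_*$ sends $[T]$ to $-[S']$. Thus the
image of $[T]$ lies entirely on the surface that is about to be flopped. The
flop replaces $S'$ by a surface $S^+$ whose general points correspond to
general lines through~$o$, and $f_*[T]$ can only be a multiple of $[S^+]$. But
in $M$ a general line through $o$ meets $F_1$ and misses $F_2$. Therefore the
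graph does not join $T$ to a general point of $S^+$, and the multiple is zero.

The example does not contradict the weaker expectation (\cite{Wan02}, \S3)
that $[\Gamma]$ becomes an isomorphism of Chow motives after adding suitable
cycles {\em not\/} contained in~$\Gamma$. Indeed, exchanging two consecutive
blow-ups is an ordinary flop, so $f$ is a composition of four ordinary flops,
and by \cite{LLW} the composition of their four graphs is such an isomorphism.
Also, the flop in Proposition~\ref{four} has relative Picard number~$3$. We do
not know whether $f_*$ can fail to be an isomorphism for a flop of relative
Picard number~$1$.

\subsection{}\label{positive}
The `if' part of Theorem~\ref{main}~(c) follows from a standard argument on
supports. We give it here, since it also shows where a kernel may be found.

\begin{lemma}\label{supp}
Let $f:Y\dashrightarrow X$ be a birational map of nonsingular projective
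$n$-folds, restricting to an open embedding on the complement of a proper
closed subset $\Theta\subset Y$. Then
\[
(f^{-1})_*\circ f_*=\id+\epsilon_*\quad,
\]
where $\epsilon$ is an $n$-cycle supported on $\Theta\times\Theta$. If $\Theta$
has codimension at least~$2$, then $\epsilon_*$ vanishes on $H^{i,j}(Y)$
whenever $\min(i,j,n-i,n-j)\le 1$.
\end{lemma}

\begin{proof}
The composition of $\Gamma$ with its transpose is supported on the set of pairs
$(y,y')$ such that $(y,x)$ and $(y',x)$ lie in $\Gamma$ for some~$x$. If either
$y$ or $y'$ is not in $\Theta$, this forces $y=y'$. The diagonal appears with
coefficient~$1$, and the first assertion follows.

A component of $\epsilon$ acts by $r_{2*}r_1^*$, where $r_1,r_2$ are the
projections to $Y$ from a resolution of the component. We may choose the
resolution so that each $r_k$ factors through a nonsingular projective variety
of dimension at most $n-2$. Then $r_1^*$ vanishes on $H^{i,j}$ if $i$ or $j$
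exceeds $n-2$, and the image of $r_{2*}$ has no part of type $(i,j)$ if $i$ or
$j$ is less than~$2$.
\end{proof}

If $f$ is a $K$-equivalence, the ramification divisors of $p$ and $q$ are
linearly equivalent. They are then equal, because an effective exceptional
divisor does not move. Hence $p$ and $q$ have the same exceptional locus, and
$f$ is an isomorphism in codimension~$1$. Applying Lemma~\ref{supp} to $f$ and
to $f^{-1}$ proves the `if' part of Theorem~\ref{main}~(c).

\subsection{}
Some other shortcomings of the graph have long been known. Kawamata and
Namikawa showed that it does not give a derived equivalence for Mukai flops
(\cite{Kaw}, \cite{Nam}), and Chaput and Fu observed that it fails to identify
integral Chow groups for a stratified Mukai flop (\cite{CF}, Example~2).
Isomorphisms are obtained by adding components to the graph for hyperk\"ahler
manifolds in \cite{Huy99}, and for stratified Mukai flops in \cite{FW}. Chen,
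Lin, and Wang compare the graph with the fiber product for toric flops
(\cite{CLW}), and Rampazzo and Zhang prove that simple $K$-equivalences
preserve rational Chow motives (\cite{RZ}). We are not aware of an earlier
$K$-equivalence of nonsingular varieties for which $f_*$ has a kernel in
rational cohomology.

The ingredients of our construction are classical. Near $F_1\cup F_2$ and
$F_1'\cup F_2'$, the threefolds $M$ and $M'$ are two small resolutions of a
compound $A_2$ singularity; see \cite{Kat}. The fact that $f\mapsto f_*$ need
not respect composition is familiar in complex dynamics; see \cite{Roe}.


\section{Proof of Proposition~\ref{four}}\label{prooffour}

\subsection{Three lines}\label{lines}
Use homogeneous coordinates $(w:u:h_1:h_2)$ on $\Pbb^3$, and let
$h_3=-h_1-h_2$. The lines are $\ell_i=\{u=h_i=0\}$, and $o$ is the origin of
$\Abb^3=\{w=1\}$. The group $\Cbb^*$ scales $u$ and the $h_i$ with weight~$1$.
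We write $E_i$ for the exceptional divisor dominating $\ell_i$, in both $M$
and~$M'$. No center is contained in an earlier exceptional divisor, so proper
and total transforms of the $E_i$ agree, and the relative canonical divisor
over $\Pbb^3$ is $E_1+E_2+E_3$. Any statement about $M$ gives one about $M'$
upon exchanging $h_1,E_1$ with $h_3,E_3$.

Let
\[
t_1=\frac u{h_1}\quad,\quad t_2=\frac u{h_1h_2}\quad,\quad
t_3=\frac u{h_1h_2h_3}\quad.
\]
After $k$ blow-ups of $\Abb^3$, the remaining centers lie in the chart with
coordinates $(t_k,h_1,h_2)$, where they have equations $t_k=h_i=0$. It follows
that the part of $M$ over $\Abb^3$ is covered by four affine spaces:
\[
\begin{array}{c|c|c|ccc}
 & \text{coordinates} & \text{weights} & E_1 & E_2 & E_3\\ \hline
U_0 & (t_1^{-1},\,u,\,h_2) & (0,1,1) & u & 1 & 1\\
U_1 & (t_1,\,t_2^{-1},\,h_1) & (0,1,1) & h_1 & t_1 & 1\\
U_2 & (t_2,\,t_3^{-1},\,h_1) & (-1,2,1) & h_1 & h_2 & t_2\\
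U_3 & (t_3,\,h_1,\,h_2) & (-2,1,1) & h_1 & h_2 & h_3
\end{array}
\]
The last three columns give local equations for the divisors. The curve $F_i$
is covered by $U_{i-1}$ and $U_i$, and $t_i$ is a coordinate on it. We record
four consequences.

\begin{itemize}
\item[(i)] The ideal $\cI=(u,h_1h_2h_3)$ of the union of the lines generates
$\cO(-E_1-E_2-E_3)$ on~$M$. A local generator is $u$ on $U_0,U_1,U_2$, and
$h_1h_2h_3$ on~$U_3$.
\item[(ii)] The function $t_1=u/h_1$ defines a morphism $M\to\Pbb^1$, which
vanishes on~$F_2$.
\item[(iii)] Since $(h_1,t_2^{-1})=t_1^{-1}\cdot(u,h_2)$, the open set
$U_0\cup U_1$ is the total space of $\cO(-1)^{\oplus 2}$ over $F_1$. The group
$\Cbb^*$ acts on it by scaling the fibers.
\item[(iv)] The intersection numbers with $(E_1,E_2,E_3)$ are
\[
\begin{array}{ll}
F_1:\ (-1,1,0)\quad, & \quad F_2:\ (0,-1,1)\quad,\\[2pt]
F_1':\ (0,1,-1)\quad, & \quad F_2':\ (1,-1,0)\quad.
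\end{array}
\]
\end{itemize}
For (iv), note that $F_i$ is the proper transform of a fiber of the $i$-th
blow-up. So it has degree $0$ on the earlier exceptional divisors and $-1$
on~$E_i$; its degrees on the later ones are read from the table.

\subsection{The contraction}\label{contr}
Explicitly, $Q^\flat$ is the quotient of $(\Cbb^2\smallsetminus 0)\times Q$ by
the action $\lambda\cdot(s,m)=(\lambda^{-1}s,\lambda m)$, where $s=(s_0,s_1)$.
Thus $P:=(\Pbb^3)^\flat$ is the projective completion of the vector bundle
$(\Abb^3)^\flat=\cO(-1)^{\oplus 3}$, whose zero-section is $o^\flat$. The
fourfolds $Y$ and $Y'$ are iterated blow-ups of $P$ along nonsingular ruled
surfaces, so they are nonsingular and projective. We keep the name $E_i$ for
$E_i^\flat$. The map $g:Y\dashrightarrow Y'$ is an isomorphism over
$P\smallsetminus o^\flat$, hence in codimension~$1$.

Let $\varphi$ be the class of a fiber over $\Pbb^1$, and let $\zeta$ be the
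class of $\{w=0\}$. Then $u$ and the $h_i$ are sections of
$\cO(\zeta-\varphi)$, and
\[
-K_P=2\varphi+\zeta+3(\zeta-\varphi)=4\zeta-\varphi\quad.
\]
The sections $w$, $s_ju$, $s_jh_i$ generate $\cO(\zeta)$. They contract
$o^\flat$ to a point, and embed its complement.

\begin{lemma}\label{antican}
The bundle $\cO(-K_Y)$ is globally generated. It has degree~$0$ on an
irreducible curve if and only if the curve is contained in $S\cup T$.
\end{lemma}

\begin{proof}
Write $-K_Y=\zeta+A$, with $A=3\zeta-\varphi-E_1-E_2-E_3$. The two generators
of $\cI$ give a surjection
\[
\cO(2\zeta)\oplus\cO(2\varphi)\twoheadrightarrow \cO(A)
\]
on $Y$, by~(i). Hence $\cO(A)$ and $\cO(-K_Y)$ are globally generated, and a
curve has anticanonical degree~$0$ precisely when both $\zeta$ and $A$ have
degree~$0$ on it.

The sections $w$ of $\cO(\zeta)$ and $uw^2$ of $\cO(A)$ do not vanish on
$S\cup T$, so all curves in $S\cup T$ have this property. Any other curve on
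which $\zeta$ has degree~$0$ is either a fiber of some $E_i$ over a point of
$P\smallsetminus o^\flat$, or a curve in $F_3^\flat$. In the first case $A$ has
degree~$1$. On $F_3^\flat$, sections of $\cO(A)$ define the map
$(t_3:s_0^2:s_0s_1:s_1^2)$ onto a quadric cone, and this map contracts only the
curve $F_3^\flat\cap T$.
\end{proof}

Let $W=\Proj\bigoplus_{m\ge 0}H^0(Y,\cO(-mK_Y))$. By Lemma~\ref{antican}, the
morphism $Y\to W$ contracts $S\cup T$ to a point $v$, and is an isomorphism
elsewhere. Since it is small, $v$ is singular; thus $v$ is the only singular
point of~$W$. The fourfold $Y'$ has the same anticanonical ring as $Y$, and the
same reasoning applies to it. Therefore $Y'\to W$ contracts $S'\cup T'$ to the
same point~$v$, and is an isomorphism elsewhere.

\subsection{The variety $X$}\label{varX}
Let $U_0',U_1'$ be the first two charts of $M'$. By~(iii), the open subset
$\Omega'=(U_0'\cup U_1')^\flat$ of $Y'$ is the total space of
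$\cO(-1,-1)^{\oplus 2}$ over $S'=\Pbb^1\times F_1'$. The formula
\[
\frac 1u\cdot(s_0,s_1)\otimes(u,h_3)\otimes(u,h_2)
\]
maps $\Omega'$ onto the cone of decomposable tensors in
$\Cbb^2\otimes\Cbb^2\otimes\Cbb^2$. A nonzero decomposable tensor determines a
line in each factor, and recording any two of these lines gives a small
resolution of the cone. The resolution $\Omega'$ records $(s_0:s_1)$ and
$(u:h_3)$. Let $\Omega^+$ be the resolution recording $(u:h_3)$ and $(u:h_2)$.
It is a vector bundle over a surface $S^+\cong\Pbb^1\times\Pbb^1$, which we
identify with the zero-section. By construction:
\begin{itemize}
\item[(v)] The functions $h_3/u$ and $h_2/u$ are the two projections
$\Omega^+\to S^+\to\Pbb^1$.
\end{itemize}

Define $X$ by gluing $\Omega^+$ to $Y'\smallsetminus S'$ along
$\Omega^+\smallsetminus S^+=\Omega'\smallsetminus S'$. Recording all three
lines gives a projective variety
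\[
Z'=B\ell_{S'}Y'=B\ell_{S^+}X\quad,
\]
whose exceptional divisor $G\cong(\Pbb^1)^3$ has normal bundle
$\cO(-1,-1,-1)$. As $Z'\to X$ is proper and surjective, $X$ is a complete
nonsingular variety. The morphism $Z'\to W$ is constant on $G$, so it descends
to~$X$.

The coordinate $t_2^{-1}$ on $F_2$ has weight~$1$. Hence $T$ is the blow-up of
$\Pbb^2$ at a point, with exceptional curve $S\cap T$; and similarly for~$T'$.
The image of $T'\cap\Omega'$ in the cone is the plane
$\Cbb^2\otimes(0,1)\otimes(0,1)$, whose proper transform in $\Omega^+$ is a
fiber of $\Omega^+\to S^+$. Thus the proper transform $T^+$ of $T'$ in $X$ is
obtained by contracting the exceptional curve, and $T^+\cong\Pbb^2$. The
morphism $X\to W$ contracts $S^+\cup T^+$ to $v$, and is an isomorphism
elsewhere. Summarizing:
\[
\xymatrix@R=16pt@C=22pt{
S\cup T \ar@{^(->}[d] & S'\cup T' \ar@{^(->}[d] & S^+\cup T^+ \ar@{^(->}[d] \\
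Y \ar@{-->}[r]^g \ar[dr] & Y' \ar@{-->}[r] \ar[d] & X \ar[dl] \\
& W
}
\]
The three morphisms to $W$ are small. So the three anticanonical bundles are
pulled back from one globally generated ample line bundle on~$W$.

\begin{lemma}\label{isflop}
The variety $X$ is projective, and $f$ is a flop.
\end{lemma}

\begin{proof}
Let $C\subset S$ and $C'\subset S'$ be general curves of the form
$\Pbb^1\times\{\text{point}\}$. The curve $C$ lies in $U_0^\flat$, which misses
$E_2$ and $E_3$; and $E_1\cdot C=-1$, since the equation $u$ of $E_1$ has
weight~$1$. Likewise, $C'$ has degrees $(0,0,-1)$ on $(E_1,E_2,E_3)$. Consider
\[
D=4\varphi+2E_2+3E_3
\]
on $Y$ and on $Y'$. By~(iv), its degrees are as follows:
\[
\begin{array}{ccc|ccc}
C & F_1 & F_2 & C' & F_1' & F_2'\\ \hline
4 & 2 & 1 & 1 & -1 & -2
\end{array}
\]
The cone of curves of $S$ is spanned by $C$ and $F_1$. That of $T$ is spanned
by $F_2$ and by $S\cap T$, which is equivalent to $C$ in~$S$. Hence $D$ is
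ample on $S$ and on~$T$.

Let $D^+$ be the proper transform of $D$ on $X$. Its pull-back to $Z'$ is
$D+kG$ for some~$k$, and this restricts to $\cO(1-k,-1-k,-k)$ on~$G$. The first
factor of $G$ is contracted in $X$, so $k=1$, and $D^+$ restricts to
$\cO(-2,-1)$ on~$S^+$. The proper transform in $Z'$ of a fiber $F_2'$ of $T'$
meets $G$ transversally at one point, and maps to a line in~$T^+$. So $D^+$ has
degree $-2+1=-1$ on this line.

Therefore $D$ is ample on the fibers of $Y\to W$, and $-D^+$ is ample on the
fibers of $X\to W$. For a proper morphism this implies relative ampleness
(\cite{Laz}, Theorem~1.7.8), and both assertions follow.
\end{proof}

\subsection{The action of the graph}\label{action}
We need to keep track of supports. Let $\pi_1,\pi_2$ be the projections from
the graph $\Gamma$ of a birational map $f:Y\dashrightarrow X$, and let
$R\subseteq Y$ be a subvariety of dimension~$k$. As $Y$ is nonsingular, there
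is a refined product $[\Gamma]\cdot_{\pi_1}[R]$ in $A_k(\pi_1^{-1}(R))$
(\cite{Ful}, \S8.1). Its push-forward is a class in the Chow group of the total
transform
\[
f(R):=\pi_2(\pi_1^{-1}(R))\quad,
\]
mapping to $f_*[R]$ in $A_kX$. We call it the {\em refined image\/} of~$R$. Its
restriction to an open subset of $X$ depends only on the part of $\Gamma$ lying
over that subset. Its formation is also compatible with multiplying all the
data by~$\Abb^1$.

In our situation $\Gamma\subseteq Y\times_WX$, so $f(S)$ and $f(T)$ are
contained in $S^+\cup T^+$. The group $A_2(S^+\cup T^+)$ is free on the two
components. Thus the refined images of $S=F_1^\flat$ and $T=F_2^\flat$ are
well-defined cycles
\[
a_1[S^+]+b_1[T^+]\quad,\quad\text{resp.}\quad a_2[S^+]+b_2[T^+]\quad.
\]

\begin{claim}\label{bcoef}
$b_1=-1$ and $b_2=0$.
\end{claim}

\begin{proof}
The graphs of $f$ and $g$ agree over the open set
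$X\smallsetminus S^+=Y'\smallsetminus S'$. Hence $b_i$ is also the coefficient
of $[T']$ in the refined image of $F_i^\flat$ under~$g$, which is a cycle on
$S'\cup T'$. Over $\Abb^1\subset\Pbb^1$, the map $g$ is the product of the
identity with the natural map $g_0:M\dashrightarrow M'$. It follows that
\[
g_{0*}[F_i]=c_i[F_1']+b_i[F_2']
\]
for some integer $c_i$, $i=1,2$. Now intersect with $E_1$. By~(iv), the
right-hand side gives~$b_i$. By the projection formula, the left-hand side
gives the degree of $(g_0^{-1})_*E_1$ on~$F_i$. As $g_0$ is an isomorphism in
codimension~$1$, this divisor is $E_1\subset M$. Therefore $b_i=E_1\cdot F_i$,
and the claim follows from~(iv).
\end{proof}

\begin{claim}\label{acoef}
$a_2=0$.
\end{claim}

\begin{proof}
It suffices to show that $f(T)$ does not contain $S^+$. Consider the rational
function
\[
\tau=\frac{h_1}u=-\frac{h_2}u-\frac{h_3}u\quad.
\]
By~(ii), $\tau$ is a morphism $Y\to\Pbb^1$, with value $\infty$ on~$T$. By~(v),
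$\tau$ is a regular function on $X$ near a general point $x$ of~$S^+$. If
$(y,x)\in\Gamma$, then $\tau\circ\pi_1$ and $\tau\circ\pi_2$ are both defined
near $(y,x)$, and they agree on a dense set. Hence
$\tau(y)=\tau(x)\ne\infty$, and $y\notin T$.
\end{proof}

The two claims show that the refined image of $T$ is the zero cycle. In
particular $f_*[T]=0$ in $A_2X$. On the other hand $[T]\ne 0$ in $H^4(Y,\Qbb)$,
since $Y$ is projective.

\subsection{}
It remains to check that the kernel is no larger. Apply Lemma~\ref{supp} with
$\Theta=S\cup T$. The $4$-cycle $\epsilon$ is then a combination of products of
the surfaces $S$ and~$T$. If $f_*\alpha=0$, then $\alpha=-\epsilon_*\alpha$ is
a combination of $[S]$ and $[T]$. So it suffices to show that
\[
f_*[S]=a_1[S^+]-[T^+]
\]
is nonzero in cohomology. The function $u/h_3$ defines a morphism
$X\to\Pbb^1$, which is constant on $T^+$ and not on~$S^+$. The product of its
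fiber class with an ample class is therefore zero on $T^+$ and positive
on~$S^+$. Since $[T^+]\ne 0$, the classes $[S^+]$ and $[T^+]$ are linearly
independent. This completes the proof of Proposition~\ref{four}.\hfill\qed


\section{Proof of Theorem~\ref{main}}\label{proofmain}

\subsection{}
Parts (a) and (b) are obtained from Proposition~\ref{four} by base change. Let
$f:Y\dashrightarrow X$ be a $K$-equivalence commuting with morphisms from $Y$
and $X$ to a projective space $\Pbb^N$, and let $Z$ be a resolution as in
\S\ref{lead}. Let $V\to\Pbb^N$ be a morphism from a nonsingular projective
variety, and denote fiber products with $V$ over $\Pbb^N$ by a subscript.

\begin{lemma}\label{basech}
Assume that $Y_V$, $X_V$, $Z_V$ are nonsingular varieties of dimension
$\dim Y+\dim V-N$, and that $p_V$, $q_V$ are birational. Then
$f_V:Y_V\dashrightarrow X_V$ is a $K$-equivalence, and
\[
f_{V*}\circ\rho_Y^*=\rho_X^*\circ f_*
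\]
on Chow groups, where $\rho_Y:Y_V\to Y$ and $\rho_X:X_V\to X$ are the
projections.
\end{lemma}

\begin{proof}
The normal bundle of $Y_V$ in $Y\times V$ is the pull-back of $T_{\Pbb^N}$, and
similarly for~$X_V$. Omitting pull-backs, adjunction gives
\[
K_{Y_V}=K_Y+K_V-K_{\Pbb^N}\quad,\quad K_{X_V}=K_X+K_V-K_{\Pbb^N}\quad,
\]
and these agree on $Z_V$. Next, in the fiber square
\[
\xymatrix@R=18pt{
Z_V \ar[r]^{\rho_Z} \ar[d]_{q_V} & Z \ar[d]^q \\
X_V \ar[r]^{\rho_X} & X
}
\]
the horizontal maps are morphisms of nonsingular varieties with the same
relative dimension. Hence $\rho_X^*\,q_*=q_{V*}\,\rho_Z^*$ (\cite{Ful},
Theorem~6.2 and Proposition~6.6). Composing with $p^*$ gives the formula.
\end{proof}

\subsection{Proof of (a)}
Let $f:Y\dashrightarrow X$ be as in Proposition~\ref{four}, and map both
fourfolds to $\Pbb^N$ by their common anticanonical system. Let
\[
V\subset\Pbb^N\times\Pbb^{n-3}
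\]
be a general hypersurface of bidegree $(1,n-2)$. By Bertini's theorem, $Y_V$,
$X_V$, and $Z_V$ are nonsingular of dimension~$n$.

The first two are anticanonical divisors in the rational varieties
$Y\times\Pbb^{n-3}$ and $X\times\Pbb^{n-3}$, so their canonical bundles are
trivial. The sequence
\[
\xymatrix@1{
0 \ar[r] & \omega_{Y\times\Pbb^{n-3}} \ar[r] & \cO_{Y\times\Pbb^{n-3}} \ar[r]
& \cO_{Y_V} \ar[r] & 0
}
\]
and Serre duality show that $Y_V$ is connected and that $H^i(\cO_{Y_V})=0$ for
$0<i<n$; the same holds for~$X_V$. The fibers of $p_V$ are connected, so $Z_V$
is connected. As $V$ is general, $p_V$ and $q_V$ are birational. Thus
Lemma~\ref{basech} applies.

To see that $Y_V$ is simply connected, we use the following form of the
Lefschetz theorem (\cite{GM}, Part~II, \S1.2). If $U$ is a nonsingular
connected variety of dimension at least~$3$, with a quasi-finite morphism to a
projective space, then the inverse image of a general hyperplane has the same
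fundamental group as~$U$. Take
\[
U=(Y\smallsetminus(S\cup T))\times\Pbb^{n-3}\quad.
\]
The map defined on $U$ by $\cO(1,n-2)$ is quasi-finite, by
Lemma~\ref{antican}. Further, $U$ is simply connected: it is the complement of
a subset of codimension~$2$ in a nonsingular projective rational variety. So
the dense open subset $U\cap Y_V$ of $Y_V$ is simply connected. It is also a
dense open subset of $X_V$. Hence $Y_V$ and $X_V$ are simply connected, and
they are Calabi-Yau $n$-folds.

Let $\Phi$ be the fiber of $V$ over the image of $v$ in $\Pbb^N$. It is a
nonsingular hypersurface in $\Pbb^{n-3}$, consisting of two points if $n=4$.
The morphisms from $Y_V$ and $X_V$ to the normalization of $W_V$ have
exceptional loci $(S\cup T)\times\Phi$ and $(S^+\cup T^+)\times\Phi$, so they
are small. The pull-back of the divisor $D$ from Lemma~\ref{isflop} shows that
$f_V$ is a flop. Finally $\rho_Y^*[T]=[T\times\Phi]$, and hence
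\[
f_{V*}[T\times\Phi]=\rho_X^*f_*[T]=0\quad.
\]
A nonzero effective cycle on a projective variety has positive degree, so its
class is nonzero both in rational cohomology and in the rational Chow
group.\hfill\qed

\subsection{Proof of (b)}
The formula $(w:s_0u:s_1u:s_0h_1:s_0h_2)$ defines a birational map
$P\dashrightarrow\Pbb^4$, which is regular where $w\ne 0$ and contracts
$o^\flat$ to a point. The induced maps from $Y$ and $X$ are also regular where
$w\ne 0$; for $X$, this is because regular functions extend across
$S^+\cup T^+$. The divisor $\{w=0\}$ is disjoint from the exceptional loci
of~$f$. So the same sequence of blow-ups, with nonsingular centers lying over
this divisor, resolves both maps. We obtain a $K$-equivalence
\[
\xymatrix@R=14pt@C=14pt{
\hat Y \ar@{-->}[rr]^{\hat f} \ar[dr] && \hat X \ar[dl] \\
& \Pbb^4
}
\]
of nonsingular projective varieties, with birational morphisms to $\Pbb^4$.
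Nothing has changed near the exceptional loci, so the refined image of $T$ is
still zero. Let $\hat Z$ resolve~$\hat f$.

A variety of dimension $n\ge 4$ has a nonsingular projective model $V$ with a
surjective morphism to $\Pbb^4$. Compose this morphism with a general
automorphism of~$\Pbb^4$. By Kleiman's transversality theorem (\cite{Kle}), the
fiber products $\hat Y_V$, $\hat X_V$, $\hat Z_V$ are then nonsingular of pure
dimension~$n$, and the inverse images in them of the exceptional loci over
$\Pbb^4$ have smaller dimension. Thus all three are irreducible and birational
to $V$, and Lemma~\ref{basech} applies. The surface $T$ maps to a point of
$\Pbb^4$. The fiber $\Phi$ of $V$ over this point is nonempty and nonsingular,
of dimension $n-4$. As before, $\hat f_{V*}[T\times\Phi]=0$.\hfill\qed

\subsection{Proof of (c)}
One implication was proved in \S\ref{positive}. For the other, suppose that
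$2\le i,j\le n-2$, and let $J$ be an abelian variety of dimension $n-4$. Let
$f$ be as in Proposition~\ref{four}. Then $f\times\id_J$ is a $K$-equivalence
of dimension~$n$, acting on cohomology as $f_*\otimes\id$. It annihilates the
nonzero subspace
\[
[T]\otimes H^{i-2,\,j-2}(J)\subseteq H^{i,j}(Y\times J)\quad.
\]
This completes the proof of Theorem~\ref{main}.\hfill\qed


\section{Proof of Corollary~\ref{nofix}}

\subsection{}
The graph $\Gamma$ is irreducible of dimension~$n$. So a class
$\gamma\in A_*(\Gamma)_\Qbb$ is the sum of a multiple $c\,[\Gamma]$ and of
classes of smaller dimension, and the latter strictly raise cohomological
degree. Since $Y$ and $X$ have the same Betti numbers (\cite{Wan98}), the
matrix of
\[
\gamma_*:H^*(Y,\Qbb)\to H^*(X,\Qbb)
\]
is block triangular with square diagonal blocks, and these blocks are given by
$c\,f_*$. The block in degree~$4$ is singular. Therefore $\gamma_*$ is not an
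isomorphism.

\subsection{}
Let $\mathcal P$ be a bounded complex of coherent sheaves on $Y\times X$, with
cohomology supported on~$\Gamma$. Its Mukai vector
$\operatorname{ch}(\mathcal P)\sqrt{\operatorname{td}(Y\times X)}$ vanishes on
the complement of $\Gamma$, so it comes from $A_*(\Gamma)_\Qbb$. The Mukai
vector of the kernel of an equivalence induces an isomorphism in rational
cohomology (\cite{Huy06}, Proposition~5.33). Hence $\mathcal P$ is not such a
kernel.

Finally, let $Y$ and $X$ be the fourfolds of Proposition~\ref{four}. The
varieties $Y$ and $Z'$ are obtained from a projective bundle over $\Pbb^1$ by
blowing up rational ruled surfaces, so their cycle maps are isomorphisms. The
same is then true for $X$, whose Chow group and cohomology are compatible
direct summands of those of~$Z'$. Thus the Mukai vector identifies rational
$K$-groups with rational cohomology, for both $Y$ and~$X$. By
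Grothendieck-Riemann-Roch, the map $K_0(Y)_\Qbb\to K_0(X)_\Qbb$ induced by
$\mathcal P$ is identified with the map induced by its Mukai vector, and so it
is not an isomorphism.\hfill\qed


\begin{thebibliography}{Wan02}

\bibitem[Alu04]{Alu04}
P.~Aluffi, {\em Chern classes of birational varieties,} Int. Math. Res. Not.
(2004), no.~63, 3367--3377.

\bibitem[Alu10]{Alu10}
P.~Aluffi, {\em Chern classes of blow-ups,} Math. Proc. Cambridge Philos. Soc.
{\bf 148} (2010), 227--242.

\bibitem[Bat]{Bat}
V.~Batyrev, {\em Birational Calabi-Yau $n$-folds have equal Betti numbers,}
New trends in algebraic geometry, London Math. Soc. Lecture Note Ser.
{\bf 264} (1999), 1--11.

\bibitem[CF]{CF}
P.-E.~Chaput and B.~Fu, {\em On stratified Mukai flops,} arXiv:math/0611470.

\bibitem[CLW]{CLW}
T.-C.~Chen, H.-W.~Lin, and S.-S.~Wang, {\em Fiber products under toric flops
and flips,} arXiv:2411.12446.

\bibitem[Fu]{Fu}
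B.~Fu, {\em Extremal contractions, stratified Mukai flops and Springer maps,}
Adv. Math. {\bf 213} (2007), 165--182.

\bibitem[FW]{FW}
B.~Fu and C.-L.~Wang, {\em Motivic and quantum invariance under stratified
Mukai flops,} J. Differential Geom. {\bf 80} (2008), 261--280.

\bibitem[Ful]{Ful}
W.~Fulton, {\em Intersection theory,} Springer, 1984.

\bibitem[GM]{GM}
M.~Goresky and R.~MacPherson, {\em Stratified Morse theory,} Springer, 1988.

\bibitem[Huy99]{Huy99}
D.~Huybrechts, {\em Compact hyperk\"ahler manifolds: basic results,} Invent.
Math. {\bf 135} (1999), 63--113.

\bibitem[Huy06]{Huy06}
D.~Huybrechts, {\em Fourier-Mukai transforms in algebraic geometry,} Oxford
University Press, 2006.

\bibitem[Kat]{Kat}
S.~Katz, {\em Small resolutions of Gorenstein threefold singularities,}
Contemp. Math. {\bf 116} (1991), 61--70.

\bibitem[Kaw]{Kaw}
Y.~Kawamata, {\em $D$-equivalence and $K$-equivalence,} J. Differential Geom.
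{\bf 61} (2002), 147--171.

\bibitem[Kle]{Kle}
S.~Kleiman, {\em The transversality of a general translate,} Compositio Math.
{\bf 28} (1974), 287--297.

\bibitem[Kol]{Kol}
J.~Koll\'ar, {\em Flops,} Nagoya Math. J. {\bf 113} (1989), 15--36.

\bibitem[KM]{KM}
J.~Koll\'ar and S.~Mori, {\em Birational geometry of algebraic varieties,}
Cambridge University Press, 1998.

\bibitem[Laz]{Laz}
R.~Lazarsfeld, {\em Positivity in algebraic geometry I,} Springer, 2004.

\bibitem[LLW]{LLW}
Y.-P.~Lee, H.-W.~Lin, and C.-L.~Wang, {\em Flops, motives, and invariance of
quantum rings,} Ann. of Math. {\bf 172} (2010), 243--290.

\bibitem[Nam]{Nam}
Y.~Namikawa, {\em Mukai flops and derived categories,} J. Reine Angew. Math.
{\bf 560} (2003), 65--76.

\bibitem[RZ]{RZ}
M.~Rampazzo and N.~Zhang, {\em A classification of simple $K$-equivalences by
roof type,} arXiv:2612.40882.

\bibitem[Roe]{Roe}
R.~Roeder, {\em The action on cohomology by compositions of rational maps,}
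arXiv:1306.2210.

\bibitem[Wan98]{Wan98}
C.-L.~Wang, {\em On the topology of birational minimal models,} J. Differential
Geom. {\bf 50} (1998), 129--146.

\bibitem[Wan02]{Wan02}
C.-L.~Wang, {\em $K$-equivalence in birational geometry,} arXiv:math/0204160.

\end{thebibliography}

\end{document}
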